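\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{Im}

\title{Complete integrability of geodesic flows with entire Grauert tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study closed real analytic Riemannian manifolds whose adapted complex structure exists on the whole tangent bundle. In every dimension, we show that such a manifold embeds in a Euclidean space so that all of its geodesics become trigonometric polynomials with a bounded number of terms. We deduce that its geodesic flow is completely integrable, in the noncommutative sense, by means of Killing tensors. These flows were previously known to have zero topological entropy. The proof derives a normal form at infinity for the complexified cometric, starting from the holomorphic symmetric matrix that controls the Levi form along each complexified geodesic.
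\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A closed connected real analytic Riemannian manifold $(M,g)$ determines a complex structure near the zero section of $TM$, singled out by the requirement that $s+it\mapsto t\dot\gamma(s)$ be holomorphic for every geodesic $\gamma$ \cite{GuS,LS}. When this \emph{adapted} structure exists on all of $TM$, one says that $(M,g)$ has an \emph{entire Grauert tube}. The goal of this article is to determine the dynamics of the geodesic flow under this hypothesis alone.

The classical examples are flat manifolds, normal homogeneous spaces, and their quotients by isometric actions \cite{Ag,Sz}. For homogeneous spaces and biquotients, integrability of the geodesic flow comes from the group in the construction \cite{BJ}. Integrability is also the tool with which the entire tubes among left invariant metrics on $\mathrm{SU}(2)$ are found in \cite{ABI}. A general entire tube comes with no group, and the question is whether its geodesic flow must still be integrable. To our knowledge the literature leaves this open. Table \ref{known} lists the general restrictions found so far, the closest to our question being the vanishing of topological entropy.

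\begin{table}[ht]
\begin{tabular}{|l|l|}\hline
Consequence of having an entire tube & Reference\\\hline\hline
nonnegative sectional curvature & Lempert--Sz\H{o}ke \cite{LS}\\\hline
a Zoll sphere is round & Burns--Leung \cite{BL}\\\hline
rational ellipticity, if $M$ is simply connected & Chen \cite{Ch}\\\hline
zero topological entropy & Su\'arez-Serrato \cite{Su}\\\hline
$TM$ is affine off a subset of codimension one & Song \cite{So}\\\hline
\end{tabular}
\medskip
\caption{Earlier results on entire Grauert tubes.}\label{known}
\end{table}

Let $\Phi_s$ be the geodesic flow on $T^*M$ and $D$ its generator. By a \emph{Killing tensor} we mean a real analytic function $K:T^*M\to\R$ that is a homogeneous polynomial on the fibers and satisfies $DK=0$. A \emph{trigonometric polynomial} is a finite sum of terms $ae^{i\lambda s}$ with $\lambda\in\R$. The following theorem collects our results and answers the question.

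\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected real analytic Riemannian manifold of dimension $n\geq1$ with entire Grauert tube.
\begin{enumerate}
\item There is a real analytic embedding $M\to\R^N$ each of whose components $f$ satisfies an equation
\[
D^df+I_1D^{d-1}f+\dots+I_df=0
\]
with Killing tensors $I_1,\dots,I_d$. Along every geodesic, $f$ is a trigonometric polynomial with at most $d$ terms.
\item There are $1\leq\ell\leq n$ and Killing tensors $K_1,\dots,K_{2n-\ell}$, independent almost everywhere, such that the components of the regular fibers of $(K_1,\dots,K_{2n-\ell})$ are isotropic $\ell$-dimensional tori. Every Killing tensor is constant on these tori, and almost every orbit of $\Phi_s$ is a dense linear orbit in one of them.
\end{enumerate}
\end{theorem}

Killing tensors are closed under Poisson brackets, so (2) is complete integrability in the noncommutative sense of \cite{MF}. By \cite{BJ}, this also yields $n$ commuting smooth first integrals that are independent on an open dense set. Integrability does not in turn imply that the tube is entire, as most surfaces of revolution show \cite{Sz}.

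Our setting was suggested by the description of $2$-nondegenerate CR models by Gregorovi\v{c} and Sykes \cite{GS}, which builds on their work with Kol\'a\v{r} \cite{GKS}. There, the geometry transversal to a leaf of the Levi kernel is encoded in one holomorphic symmetric matrix $\mathbf S(\zeta)$, and in the pseudoconvex case the transversal Levi form is $(\mathrm{Id}-\overline{\mathbf S}\mathbf S)^{-1}$. The same formula holds along a complexified geodesic, where $\mathbf S$ is the Cayley transform of the matrix introduced by Lempert and Sz\H{o}ke \cite{LS}. While \cite{GS} extracts local invariants from the Taylor coefficients of $\mathbf S$, we apply the Schwarz lemma to it on a whole half-plane. We then pass to a weighted homogeneous model in which, as in \cite{GS}, some variables have weight zero. A priori such a model depends on arbitrary functions of these variables, as the CR models do. The main point of the proof is that here it does not.

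Section \ref{leaves} derives the estimates along the leaves. In Section \ref{growth}, we study the algebra of holomorphic functions of exponential growth and prove an asymptotic eikonal equation for them (Proposition \ref{eikonal}). On the way we need a birational algebraic model of the tube. Results of this kind are due to Song \cite{So}, following \cite{AB,Bu,De85}, and we prove the quantitative version that we use. Section \ref{normal} turns growth rates along geodesics into valuations and obtains the normal form (Proposition \ref{nf}). Lastly, Section \ref{integrals} integrates the normal form and proves Theorem \ref{main}.

\section{Invariants along the leaves: the matrix $\mathbf S$ and the cometric}\label{leaves}

Let $X$ denote $TM$ with its adapted complex structure $I$, and put $u(v)=|v|$ and $SM=\{u=1\}$. We use the following facts from \cite{GuS} and \cite[Section 5]{LS}. Near the zero section, $X$ is a complexification of $M$, and $v\mapsto-v$ is antiholomorphic. The function $u$ is plurisubharmonic and $u^2$ is strictly plurisubharmonic, so $X$ is Stein. The K\"ahler form $\omega=i\partial\bar\partial u^2$ is the canonical symplectic form.

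Norms and integrals on $X$ refer to $\omega$. At the point $tv$ with $v\in SM$, the volume form is a constant multiple of $t^{n-1}dt\,d\mu(v)$, where $\mu$ is the flow invariant Liouville measure. We identify vectors with covectors by $g$, but write $T^*M$ when we mean the phase space.

Let us fix $v\in SM$ with geodesic $\gamma_v$, and write $\zeta=s+it$ and $\psi_v(\zeta)=t\dot\gamma_v(s)$. Differentiating $\psi$ in a family of geodesics extends each Jacobi field $J$ along $\gamma_v$ to a holomorphic section of $\psi_v^*TX$, whose horizontal and vertical parts are $J(s)$ and $tJ'(s)$. Choose an orthonormal basis $e_1,\dots,e_n=v$, and let $\xi_j$ and $\eta_j$ be the extended Jacobi fields with initial data $(e_j,0)$ and $(0,e_j)$. Constancy of the Wronskian gives
\[
\omega(\xi_j,\xi_k)=\omega(\eta_j,\eta_k)=0,\qquad\omega(\xi_j,\eta_k)=t\delta_{jk}.
\]
For $t>0$ the $\xi_j$ span a Lagrangian subspace, so they form a complex frame with a real Gram matrix $G$. Write $\eta_k=\sum_jZ_{jk}\xi_j$ with $Z$ holomorphic. The remaining relations become
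\begin{equation}\label{gram}
Z^T=Z,\qquad G=t(\im Z)^{-1}.
\end{equation}
In other words, $\mathbf S=(Z-i)(Z+i)^{-1}$ is holomorphic and symmetric, and the Levi form of $u^2$ in the frame $\eta_j+i\xi_j$ is $4t(\mathrm{Id}-\overline{\mathbf S}\mathbf S)^{-1}$.

For nonzero $a\in\R^n$, the function $a^TZa$ maps the upper half-plane to itself, and $Z(i)$ ranges over a compact set as $v$ and the basis vary. The Schwarz--Pick lemma therefore gives, uniformly in $v$,
\begin{equation}\label{pick}
\|Z\|\leq C\frac{|\zeta+i|^2}{t},\qquad\im Z\geq\frac{t}{C|\zeta+i|^2},\qquad|a^TZ'a|\leq\frac{a^T(\im Z)a}{t}.
\end{equation}
Since $d\Phi_s$ maps $J(i)$ to $J(s+i)$, we can conclude the following.

\begin{corollary}\label{poly}
The differential $d\Phi_s$ grows at most polynomially in $s$, locally uniformly off the zero section.
\end{corollary}

Let us next consider the cometric $g^{-1}$, whose continuation is also studied in \cite{AB}.

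\begin{proposition}\label{cometric}
The tensor $g^{-1}$ extends holomorphically to $X$, and the section $\sigma=\det g^{-1}$ of $K_X^{-2}$ is bounded. For holomorphic $f$, the vector field $\nabla f=g^{-1}(df,\cdot)$ satisfies
\begin{equation}\label{radial}
2(\nabla f)u=-i(f\circ\psi_v)'(\zeta)\quad\text{at }\psi_v(\zeta),\ t>0.
\end{equation}
\end{proposition}

\begin{proof}
At real points where the $\xi_j$ are independent, the Wronskian relations show that $Z'$ is inverse to the matrix $g(\xi_j,\xi_k)$. Hence $\sum Z'_{jk}\xi_j\otimes\xi_k$ is the analytic continuation of $g^{-1}$ along $\psi_v$. These continuations define a smooth tensor on $X$.

For holomorphic $f$ and $h$, the function $\phi=g^{-1}(df,dh)$ is then holomorphic near $M$ and along each leaf. Thus $d\phi(J)$ is holomorphic in $\zeta$ for each Jacobi field $J$, and the relations $d\phi(\eta_k)=\sum_jZ_{jk}d\phi(\xi_j)$ propagate from small $t$ to all $t>0$. As $\im Z$ is invertible, they say that $d\phi$ is complex linear. Since $X$ is Stein, $g^{-1}$ is holomorphic.

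By \eqref{gram} and \eqref{pick}, $|\sigma|=t^n|\det Z'|/\det\im Z\leq2^n$. Finally, $\xi_n=\psi_v'$ and $\eta_n=\zeta\xi_n$, so $Z_{jn}=\zeta\delta_{jn}$. From $du(\xi_j)=0$ and $du(\eta_j)=t\delta_{jn}$ we get $du(I\xi_j)=\delta_{jn}$. Hence $2\partial u(\xi_j)=-i\delta_{jn}$, which gives \eqref{radial}.
\end{proof}

We denote by $\Omega_{k,a}$ the space of holomorphic $n$-forms $\alpha$ on $X$ with
\[
\|\alpha\|_{k,a}^2=\int_X|\alpha|^2e^{-2ku}(1+u)^{-2a}<\infty,
\]
and put $\Omega_k=\Omega_{k,0}$ and $\alpha_v=\alpha(\xi_1,\dots,\xi_n)$.

\begin{proposition}\label{pointwise}
Let $\alpha$ be a holomorphic $n$-form and $k\geq0$. Suppose that $e^{-kt}\alpha_v(\zeta)$ has polynomial growth on $\{t\geq1\}$ for almost every $v\in SM$. Then $|\alpha|\leq C(1+u)^ne^{ku}$. This applies to every $\alpha\in\Omega_k$.
\end{proposition}

\begin{proof}
By \eqref{gram} and \eqref{pick},
\[
|\alpha_v(\zeta)|\leq C|\zeta+i|^n|\alpha(\psi_v(\zeta))|\quad(t>0),\qquad|\alpha(tv)|\leq C|\alpha_v(it)|\quad(t\geq1).
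\]
So $(\zeta+i)^{-n}e^{ik\zeta}\alpha_v$ is bounded on $t=1$ by a constant independent of $v$. For almost every $v$, the Phragm\'en--Lindel\"of theorem gives the same bound on $t\geq1$. The estimate follows by continuity.

If $\alpha\in\Omega_k$, then invariance of $\mu$ and Fubini's theorem show that $|\alpha\circ\psi_v|^2e^{-2kt}(1+s^2)^{-1}$ is integrable on $\{t\geq\frac12\}$ for almost every $v$. The mean value inequality for $\alpha_v$ then gives the required growth.
\end{proof}

\section{Functions and forms of exponential growth}\label{growth}

Let $\cA_k$ be the space of holomorphic functions on $X$ that are $O(e^{ku})$, let $\cA=\bigcup_{k\geq0}\cA_k$, and let $\cK$ be the fraction field of $\cA$. The Phragm\'en--Lindel\"of theorem on the leaves shows that
\begin{equation}\label{PL}
|f|\leq e^{ku}\max_M|f|\qquad\forall\,f\in\cA_k.
\end{equation}
So there is a least $k\geq0$ with $f\in\cA_k$, which we call $\deg f$. By Liouville's theorem, it is positive unless $f$ is constant.

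\subsection{Frequencies along geodesics}

The \emph{spectrum} of a function $\phi$ of polynomial growth on $\R$ is the support of its Fourier transform, normalized so that $e^{-i\lambda s}$ has spectrum $\{\lambda\}$. Suppose it is compact with maximum $\lambda$. By the Paley--Wiener--Schwartz theorem, $\phi$ is entire and $e^{-\lambda t}\phi(\zeta)$ has polynomial growth on $\{t\geq0\}$. By the Ahlfors--Heins theorem \cite[Chapter 7]{Bo},
\begin{equation}\label{AH}
\lim_{R\to\infty}R^{-1}\log|\phi(Re^{i\theta})|=\lambda\sin\theta\quad\text{for almost every }\theta\in(0,\pi).
\end{equation}

\begin{definition}
Let $\cB$ be the algebra of real analytic, fiberwise polynomial functions $F:T^*M\to\C$ for which there is a $k$ such that $s\mapsto F(\Phi_sv)$ has spectrum in $[-k|v|,k|v|]$ for all $v$. For $v\neq0$, we denote by $\Lambda_v(F)$ the maximum of this spectrum divided by $|v|$.
\end{definition}

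For $F\neq0$, the function $v\mapsto\Lambda_v(F)$ belongs to $L^\infty(T^*M)$. Restricting to $M$ and pulling back embeds $\cA$ in $\cB$, and $\deg f=\operatorname{ess\,sup}_v\Lambda_v(f)$. The Hamiltonian $H=\frac12|v|^2$ lies in $\cB$, with $\Lambda_v(H)=0$.

\begin{proposition}\label{spectra}
The algebra $\cB$ is closed under Poisson brackets. For nonzero $F,G\in\cB$ and almost every $v$, the following hold.
\begin{enumerate}
\item $\Lambda_v(FG)=\Lambda_v(F)+\Lambda_v(G)$ and $\Lambda_v(F+G)\leq\max(\Lambda_v(F),\Lambda_v(G))$.
\item For every tangent vector $J$ at $v$, the spectrum of $s\mapsto d(F\circ\Phi_s)(J)$ is contained in that of $s\mapsto F(\Phi_sv)$.
\item $\Lambda_v(\{F,G\})\leq\Lambda_v(F)+\Lambda_v(G)$.
\item If $\Lambda_v(F)\neq\Lambda_v(G)$, then $\Lambda_v(G\,DF-F\,DG)=\Lambda_v(F)+\Lambda_v(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Additivity in (1) follows from \eqref{AH}, and the inequality is clear. For a test function $\chi$, the integral $\int F(\Phi_sv)\hat\chi(s)\,ds$ is $C^1$ in $v\neq0$ by Corollary \ref{poly}. Its differential thus vanishes almost everywhere on its zero set. Letting $\chi$ run through a countable dense set of test functions on each rational interval proves (2).

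Since $\{F,G\}\circ\Phi_s=\{F\circ\Phi_s,G\circ\Phi_s\}$, we obtain (3). We also obtain a two-sided bound on the spectrum of $\{F,G\}$ for almost every $v$, and hence for every $v$ by continuity.

If the equality in (4) fails, then by \eqref{AH} the logarithmic derivative of $(F/G)(\Phi_sv)$, continued to complex $s$, decays exponentially on almost every ray in the upper half-plane. So $F/G$ has a finite nonzero limit on these rays, and \eqref{AH} gives $\Lambda_v(F)=\Lambda_v(G)$.
\end{proof}

For $f,h\in\cA$, put $\Gamma(f,h)=g^{-1}(df,dh)$. This function is holomorphic on $X$ and equals $\pm\{f,Dh\}$ on $T^*M$. Therefore
\begin{equation}\label{gamma}
\Gamma(f,h)\in\cA,\qquad\Lambda_v(\Gamma(f,h))\leq\Lambda_v(f)+\Lambda_v(h)\quad\text{for almost every }v.
\end{equation}
Let $\cE_k$ be the span of the forms $f_0\,df_1\wedge\dots\wedge df_n$ with $f_j\in\cA$ and $\deg(f_0\cdots f_n)\leq k$. For such a form, $\alpha_v=f_0\det(df_i(\xi_j))$ has compact spectrum in $(-\infty,k]$ for almost every $v$, by Proposition \ref{spectra}. So Proposition \ref{pointwise} applies to it. Together with \eqref{gamma} and the Leibniz rule for the Lie derivative $L$, this gives the following.

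\begin{corollary}\label{Ek}
We have $\cE_k\subset\Omega_{k,2n}$. If $f\in\cA_\lambda$, then $f\cE_k$ and $L_{\nabla f}\cE_k$ are contained in $\cE_{k+\lambda}$.
\end{corollary}

\subsection{A birational model}

We recall two existence theorems for holomorphic forms of top degree on a Stein manifold.

(H) Let $\psi$ be smooth and strictly plurisubharmonic, and let $\chi$ be a real cutoff function with $i\partial\chi\wedge\bar\partial\chi\leq\Theta\,i\partial\bar\partial\psi$ for a function $\Theta$. If $\alpha$ is holomorphic near the support of $\chi$, there is a $\beta$ such that $\chi\alpha-\beta$ is holomorphic and $\int|\beta|^2e^{-\psi}\leq\int\Theta|\alpha|^2e^{-\psi}$. The weight may have finitely many logarithmic poles off the support of $d\chi$ \cite{De82}.

(OT) Let $\psi$ be plurisubharmonic and $h$ holomorphic without critical points. For every holomorphic form $\alpha$ of top degree on $\{h=0\}$ with $\int|\alpha|^2e^{-\psi}<\infty$, there is a holomorphic $\beta$ that equals $\alpha\wedge dh$ on $\{h=0\}$ and satisfies $\int|\beta|^2e^{-\psi}(1+|h|^2)^{-2}\leq C\int|\alpha|^2e^{-\psi}$, with $C$ universal \cite{OT}.

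We apply (H) with weights built from $\varphi=\sqrt{1+u^2}$. This function is smooth and strictly plurisubharmonic, and $0\leq\varphi-u\leq1$.

\begin{proposition}\label{model}
The following hold.
\begin{enumerate}
\item Finitely many elements of $\cA$ that are real on $M$ embed $M$ in a Euclidean space.
\item The spaces $\cA_k$ and $\Omega_k$ are finite dimensional, and $\cK$ is finitely generated of transcendence degree $n$.
\item There are $c>0$ and a nonzero $\phi\in\cA$ such that, for every $k>0$, finitely many $h_j\in\cA_{k+c}$ satisfy $|\phi|e^{ku}\leq\sum|h_j|$ on $X$.
\item There are a smooth affine variety $V$ with function field $\cK$ and a nonzero $q\in\cA$ such that the natural map $\{q\neq0\}\to V$ is a finite covering.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Given two points, use (H) with $2k\varphi$ plus cutoffs of $(n+1)\log|z|^2$ in charts centered at them. For large $k$, this gives elements of $\Omega_k$ with arbitrary $1$-jets at the two points. For $\alpha,\beta\in\Omega_k$, the function $\sigma\alpha\beta$ lies in $\cA_{2k+1}$ by Propositions \ref{cometric} and \ref{pointwise}. As $\sigma$ has no zeros on $M$, the algebra $\cA$ separates points and tangent vectors of $M$. It is stable under $f\mapsto\overline{f(-\,\cdot\,)}$, so (1) follows by compactness.

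(2) We use Siegel's argument. Cover $M$ by finitely many coordinate balls whose doubles lie in $\{u\leq1\}$. If $f\in\cA_k$ vanishes to order $l$ at their centers, then \eqref{PL} and the Schwarz lemma give $\max_M|f|\leq2^{-l}e^k\max_M|f|$. Hence $\dim\cA_k=O(k^n)$, and $\Omega_k$ embeds in $\cA_{2k+1}$. Choose $y_1,\dots,y_n\in\cA_a$ with $dy=dy_1\wedge\dots\wedge dy_n\neq0$. If $d$ elements of $\cA_b$ are linearly independent over $\C(y)$, then $d\binom{l+n}{n}\leq\dim\cA_{al+b}$ for all $l$. This bounds $d$ independently of $b$, so $\cK$ is finite over $\C(y)$.

(3) Let $x$ be a point of the Stein manifold $\{dy\neq0\}$. Start from the function on the discrete set $\{y=y(x)\}$ that is $1$ at $x$ and $0$ elsewhere, and apply (OT) $n$ times, with $h=y_j-y_j(x)$. We obtain a form $\beta$ with $\beta(x)=\pm dy$ and
\[
\int|\beta|^2e^{-2ku}\prod_j\big(1+|y_j-y_j(x)|^2\big)^{-2}\leq Ce^{-2ku(x)}.
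\]
Being locally square integrable, $\beta$ extends to $X$, and its norm in $\Omega_{k+2na}$ is at most $C(1+|y(x)|^2)^ne^{-ku(x)}$. Expanding $\beta$ in an orthonormal basis $\beta_j$ of this space gives
\[
e^{ku}\leq C(1+|y|^2)^n\sum_j|\beta_j/dy|.
\]
We take $\phi=\sigma\,(dy)^2$, and for the $h_j$ we take constant multiples of the products of $\sigma\beta_j\,dy$ with monomials in $y$ of degree at most $2n$.

(4) Choose finitely many elements of $\cA$ that generate $\cK$ and include the $y_j$, $\phi$, and the $h_j$ for $k=1$. They map $X$ to an irreducible affine variety with function field $\cK$. Let $q\neq0$ be a regular function on it that is divisible by $\phi$ and has smooth nonvanishing locus $V$. The map from $\{q\neq0\}\subset X$ to $V$ is a local biholomorphism because $dy\neq0$, and it is proper by (3). So it is a finite covering of the connected manifold $V$.
\end{proof}

Note that (4) persists if $V$ is replaced by the complement of a principal divisor.

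\subsection{The eikonal equation}

The next statement is an analogue at infinity of the strong openness theorem of Guan and Zhou \cite{GZ}. Finite dimensionality makes its proof short.

\begin{proposition}\label{open}
For every $k>0$ there is a $0<k'<k$ with $\Omega_k=\Omega_{k'}$.
\end{proposition}

\begin{proof}
Let $\alpha\in\Omega_k$. For large $R$, the function $\psi=2k\varphi-\varphi/R-\log(1+\varphi/R)$ is strictly plurisubharmonic, and $i\partial\bar\partial\psi\geq(R+\varphi)^{-2}i\partial\varphi\wedge\bar\partial\varphi$. Let $\chi=\chi_0(\varphi/R)$, where $\chi_0$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. In (H) we can take for $\Theta$ a constant, independent of $R$, times the indicator function of $\{R\leq\varphi\leq2R\}$. We get
\[
\int|\beta|^2e^{-\psi}\leq C\int_{\varphi\geq R}|\alpha|^2e^{-2ku}.
\]
Thus $\chi\alpha-\beta$ belongs to $\Omega_{k-1/(2R)}$ and tends to $\alpha$ in $\Omega_k$ as $R\to\infty$. So the increasing union of the $\Omega_{k'}$ with $k'<k$ is dense in the finite dimensional space $\Omega_k$.
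\end{proof}

\begin{proposition}\label{eikonal}
Let $f\in\cA$ have degree $\lambda>0$, and put $E=\Gamma(f,f)+\lambda^2f^2$. For every $\alpha\in\cE_k$, we have $E^{2n}\alpha\in\Omega_{k'}$ for some $0<k'<k+4n\lambda$.
\end{proposition}

\begin{proof}
Define $T_k:\cE_k\to\cE_{k+\lambda}$ by $T_k\alpha=L_{\nabla f}\alpha+(k+\lambda)\lambda f\alpha$. We claim that, for $a\geq0$,
\begin{equation}\label{gain}
T_k(\cE_k\cap\Omega_{k,a+1})\subset\Omega_{k+\lambda,a}.
\end{equation}
By \eqref{PL}, the function $e^{i\lambda\zeta}f(\psi_v(\zeta))$ is bounded on $\{t\geq-1\}$, uniformly in $v$. Cauchy's estimate and \eqref{radial} give
\begin{equation}\label{cauchy}
|2(\nabla f)u+\lambda f|\leq Ce^{\lambda u}/(1+u).
\end{equation}
For $0<\varepsilon<1$, consider the $L^2$ product with the locally Lipschitz weight $W=e^{-2(k+\lambda+\varepsilon)u}(1+u)^{-2a}$. Since $L_{\nabla f}\alpha=d(\iota_{\nabla f}\alpha)$, Stokes' theorem gives, for $\beta\in\cE_{k+\lambda}$,
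\[
\langle T_k\alpha,\beta\rangle_W=\langle\rho\alpha,\beta\rangle_W,\qquad
\rho=(k+\lambda)\big(2(\nabla f)u+\lambda f\big)+2\Big(\varepsilon+\frac a{1+u}\Big)(\nabla f)u.
\]
To justify this, insert a cutoff $\chi_0(u/R)$ and let $R\to\infty$, using Corollary \ref{Ek} and $|(\nabla f)u|\leq Ce^{\lambda u}$. By \eqref{cauchy}, $|\rho|e^{-(\lambda+\varepsilon)u}\leq C/(1+u)$ with $C$ independent of $\varepsilon$. Taking $\beta=T_k\alpha$ yields $\|T_k\alpha\|_W\leq C\|\alpha\|_{k,a+1}$, and $\varepsilon\to0$ proves \eqref{gain}.

Now $E\alpha=T_{k+\lambda}(f\alpha)-fT_k\alpha$. So multiplication by $E$ maps $\cE_k\cap\Omega_{k,a+1}$ into $\cE_{k+2\lambda}\cap\Omega_{k+2\lambda,a}$. Starting from Corollary \ref{Ek}, after $2n$ steps we have $E^{2n}\alpha\in\Omega_{k+4n\lambda}$. Proposition \ref{open} finishes the proof.
\end{proof}

\section{A normal form for the cometric at infinity}\label{normal}

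By \eqref{gamma}, $g^{-1}$ is a rational tensor on every variety with function field $\cK$. We first state its normal form, and then prove it in Subsections \ref{sub1}--\ref{sub4}.

\begin{proposition}\label{nf}
Let $f\in\cA$ be nonzero. There are a smooth projective variety $Y$ with function field $\cK$, a point $o\in Y$, and local coordinates $x_1,\dots,x_r,z_1,\dots,z_{n-r}\in\cK$ at $o$, with $r\geq1$ and $x(o)=0$, such that $f$ is a Laurent monomial in $x$ times a unit and
\begin{equation}\label{nfeq}
g^{-1}=\sum_{i,j=1}^rb_{ij}\,x_i\partial_{x_i}\otimes x_j\partial_{x_j}+O(x).
\end{equation}
Here $b$ is a constant real symmetric matrix whose range contains a vector with positive entries. The term $O(x)$ is a tensor whose coefficients in the frame $x_i\partial_{x_i},\partial_{z_j}$ are holomorphic at $o$ and vanish on $\{x=0\}$.
\end{proposition}

\subsection{Valuations defined by the flow}\label{sub1}

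Let $y_1,\dots,y_n$ be as above, with conjugate momenta $p_1,\dots,p_n$. The field $\cL=\cK(p_1,\dots,p_n)$ is the function field of $T^*V$. It contains $H$ and is closed under Poisson brackets. Since $Dy_i=\sum_j\Gamma(y_i,y_j)p_j$, it lies in the fraction field of $\cB$. So $v\mapsto\Lambda_v(F)$ is a well defined element of $L^\infty(T^*M)$ for each $F\in\cL^*$.

Applying a character of $L^\infty(T^*M)$ to $-\Lambda_v(F)$ defines a real valuation $w$ of $\cL$ over $\C$. These valuations form a set $\cV$ that is compact for pointwise convergence. Characters preserve products and order, so Proposition \ref{spectra} gives
\begin{gather}
w(\{F,G\})\geq w(F)+w(G),\label{v1}\\
w(DF)\geq w(F),\quad\text{with equality if }w(F)\neq0,\label{v2}\\
\deg f=-\min_{w\in\cV}w(f)\qquad\forall\,f\in\cA\setminus\{0\}.\label{v3}
\end{gather}

We write $\gr_w$ for the graded ring associated with $w$, and call the image of an element in it its \emph{initial form}. A derivation $\partial$ is \emph{monotone} if $w(\partial F)\geq w(F)$ for all $F$, in which case it induces a derivation of $\gr_w$. We need two standard facts. First, in an extension of valued fields, the transcendence degree of the extension of graded rings is at most that of the fields (Abhyankar's inequality). Second, in residue characteristic zero, a monotone derivation remains monotone on any algebraic extension of the valued field \cite[Sections 6.2--6.3]{ADH}.

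\subsection{The graded rings have full dimension}\label{sub2}

The following proof adapts Kaplansky's treatment of pseudo-convergent sequences \cite{Ka}. It is close to the theorem of Grigoriev and Singer \cite{GrS} that the exponents of a series solving an algebraic differential equation cannot accumulate.

\begin{proposition}\label{abh}
For every $w\in\cV$, the ring $\gr_w\cK$ has transcendence degree $n$.
\end{proposition}

\begin{proof}
By Abhyankar's inequality, it suffices to show that $\gr_w\cL$ has transcendence degree $2n$. We may assume that $w$ is nontrivial, and we extend $w$ and $D$ to an algebraic closure $\overline{\cL}$. Choose $x_1,\dots,x_r\in\cL$ whose values form a basis of $w(\cL^*)\otimes\mathbb Q$, and $z_1,\dots,z_{r'}\in\cL$ whose residues form a transcendence basis of the residue field. Let $\kappa\subset\overline{\cL}$ be the algebraic closure of $\C(z)$. Fixing compatible roots of the $x_i$, put
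\[
P=\bigoplus_{m\in\mathbb Q^r}\kappa\,x^m\subset\overline{\cL}.
\]
Initial forms identify $P$ with $\gr_w\overline{\cL}$, so $D$ induces a degree preserving derivation $D_0$ of $P$. The difference $D-D_0$ is a combination of the $x_i\partial_{x_i}$ and $\partial_{z_j}$ with coefficients of positive value. Hence there is a $\delta>0$ with
\begin{equation}\label{gap}
w(Da-D_0a)\geq w(a)+\delta\qquad\forall\,a\in P.
\end{equation}

First, $D_0$ kills no nonzero homogeneous element of nonzero degree. Otherwise a power of such an element has the form $ab$, with $a\in\kappa$ and $b\in\gr_w\cL$. Taking the norm from the extension of the residue field of $\cL$ generated by $a$ gives such an element in $\gr_w\cL$, contrary to \eqref{v2}. It follows that nonzero homogeneous elements $a_0,\dots,a_l$ of distinct degrees have nonzero Wronskian with respect to $D_0$. Indeed, this Wronskian is $a_0^{l+1}$ times that of $D_0(a_1/a_0),\dots,D_0(a_l/a_0)$, and we can use induction.

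Next, we show that $P$ is dense in $\overline{\cL}$. Given $F\in\overline{\cL}$, subtract its initial form $a_1\in P$, then the initial form $a_2$ of the remainder, and so on. If $F$ is not in the closure of $P$, then the values $\gamma_j=w(a_j)$ increase strictly to a finite limit $\gamma$. Replacing $F$ by a remainder, we may assume $\gamma_1>\gamma-\delta$. Put
\[
\mathbf y=(D^lF)_{0\leq l\leq2n},\qquad\mathbf y_j=\Big(\sum_{i\leq j}D_0^la_i\Big)_{0\leq l\leq2n}\in P^{2n+1}.
\]
By \eqref{gap} and monotonicity, every entry of $\mathbf y-\mathbf y_j$ has value at least $\gamma_{j+1}$. We claim that every nonzero complex polynomial $Q$ in $2n+1$ variables satisfies
\begin{equation}\label{kap}
w(Q(\mathbf y))<\beta+\gamma,\qquad\text{where }\beta=\min_lw(\partial_lQ(\mathbf y)).
\end{equation}
This implies $Q(\mathbf y)\neq0$, which is absurd in transcendence degree $2n$.

We prove \eqref{kap} by induction on the degree of $Q$, the constant case being clear. For nonconstant $Q$, the induction hypothesis shows that $\beta$ is finite and that
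\[
w(\partial^\alpha Q(\mathbf y))+|\alpha|\gamma>\beta+\gamma\quad\text{for all multi-indices with }|\alpha|\geq2.
\]
Let $c_l\in P$ be the initial form of $\partial_lQ(\mathbf y)$ if its value is $\beta$, and zero otherwise. Suppose that \eqref{kap} fails. For a sufficiently large fixed $J$, Taylor's formula at $\mathbf y$ then gives
\[
w\Big(Q(\mathbf y_J)+\sum_lc_l\,(\mathbf y-\mathbf y_J)_l\Big)\geq\beta+\gamma.
\]
Writing $\mathcal P=\sum_lc_lD_0^l\neq0$, we obtain
\[
w\Big(Q(\mathbf y_J)+\sum_{J<i\leq j}\mathcal Pa_i\Big)\geq\beta+\gamma_{j+1}\qquad\forall\,j>J.
\]
So for $i>J$, the component of $Q(\mathbf y_J)\in P$ of degree $\beta+\gamma_i$ is $-\mathcal Pa_i$. An element of $P$ has finitely many components, so $\mathcal Pa_i=0$ for all large $i$. This contradicts the nonvanishing of Wronskians. Thus \eqref{kap} holds, and $P$ is dense.

Finally, suppose $r+r'<2n$. Then some nonzero derivation $\partial$ of $\cL$ kills $\C(x,z)$. Hamiltonian derivations span all derivations of $\cL$ over $\C$, so by \eqref{v1} a nonzero multiple of $\partial$ is monotone. Its extension to $\overline{\cL}$ is continuous and kills the dense subring $P$, which is a contradiction.
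\end{proof}

\subsection{A common chart}\label{sub3}

From now on we restrict the valuations to $\cK$. As in the construction of the Shilov boundary, compactness and Zorn's lemma give a minimal closed set $\cV_0$ of these restrictions for which \eqref{v3} still holds. We say that $e\in\cA\setminus\{0\}$ \emph{peaks at} $w\in\cV_0$ if $w(e)=-\deg e$, and \emph{peaks in} an open set $U\subset\cV_0$ if all such $w$ lie in $U$. By minimality, for every nonempty open $U$ some $e$ peaks in $U$. For any $h\in\cK^*$ and all large $N$, the product $e^Nh$ then also peaks in $U$, provided it belongs to $\cA$.

\begin{proposition}\label{baire}
There are $f_1,\dots,f_n\in\cA$ and a nonempty open set $U\subset\cV_0$ such that the initial forms of $f_1,\dots,f_n$ are algebraically independent for every $w\in U$.
\end{proposition}

\begin{proof}
Call a basis $(e_i)$ of $\cA_k$ adapted to $w$ if $w(\sum c_ie_i)=\min_{c_i\neq0}w(e_i)$ for all constants $c_i$. Let us show that every nonempty open $U$ contains a nonempty open set with a common adapted basis.

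For $\mu\in\R$, the subspace $\{e\in\cA_k:w(e)>\mu\}$ can only grow under small changes of $w$, so it is locally constant on an open dense set. By Baire's theorem, there is a dense set $\mathcal G$ at whose points it is locally constant for every rational $\mu$. Choose $w\in\mathcal G\cap U$ for which the flag formed by these subspaces is longest. Nearby points of $\mathcal G$ have a flag refining it, and hence the same flag. A basis compatible with this flag is adapted to those points, and by continuity to all points near $w$.

For a given $n$-tuple, the set of $w$ for which the initial forms are algebraically independent is closed. Indeed, the condition says that each nonzero polynomial in the tuple has the least value of its monomials. Suppose that all these closed sets have empty interior. Then we can choose nonempty open sets $U_k$ for $k=1,2,\dots$, with $\overline{U_{k+1}}\subset U_k$, such that $\cA_k$ has a common adapted basis on $U_k$ and no $n$ members of this basis have independent initial forms at any point of $U_k$. At a point $w\in\bigcap U_k$, the initial forms of the $k$th basis span $\gr_w\cA_k$. So $\gr_w\cA$ has transcendence degree less than $n$, contrary to Proposition \ref{abh}.
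\end{proof}

Let us fix these data, and put
\[
\vartheta=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n},\qquad B_{ij}=\frac{\Gamma(f_i,f_j)}{f_if_j}.
\]
By resolution of singularities, choose a smooth projective model $Y$ of $\cK$ on which the $B_{ij}$ are morphisms to $\mathbb P^1$, and on which the zeros and poles of $f,f_1,\dots,f_n$ lie in a simple normal crossing divisor.

Let $w\in U$. At a general point of its center on $Y$, take coordinates $x_1,\dots,x_r,z_1,\dots,z_{n-r}$ in which this divisor is $x_1\cdots x_r=0$. Then $\vartheta=a\,\frac{dx}{x}\wedge dz$ with $a$ regular. The derivations $f_i\,\partial/\partial f_i$ are monotone on $\C(f_1,\dots,f_n)$, and hence on $\cK$. Let $\Delta$ be the determinant of the logarithmic derivatives of $(x,z)$ with respect to them. We have
\[
a\,z_1\cdots z_{n-r}\,\Delta=1.
\]
All factors have nonnegative value, so they all have value zero. By the Jacobian criterion in $\gr_w\cK$, the initial forms of $(x,z)$ are algebraically independent. Therefore the center of $w$ is a component $S$ of $\{x=0\}$, and $w$ is the monomial valuation
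\begin{equation}\label{mono}
w\Big(\sum a_mx^m\Big)=\min_{a_m\neq0}\langle m,\nu\rangle,\qquad\nu_i=w(x_i)>0,
\end{equation}
of the completed local ring $\C(S)[[x]]$.

Having center inside a given closed subvariety is an open condition on $w$. Choosing $w\in U$ with $r$ maximal and shrinking $U$, we may thus assume that every $w\in U$ has center $S$ and is given by \eqref{mono} for some weights $\nu$. Some nonconstant function peaks in $U$, so $r\geq1$.

Moreover, $w(a)=0$, and $w(B_{ij})\geq0$ by \eqref{gamma}. So at a general point $o\in S$, the forms $df_i/f_i$ generate the same module as the $dx_i/x_i$ and $dz_j$, and the $B_{ij}$ are regular. Hence $g^{-1}$ has regular coefficients at $o$ in the frame $x_i\partial_{x_i},\partial_{z_j}$.

\subsection{The weighted homogeneous part}\label{sub4}

Let $\Gamma_0$ be obtained from $g^{-1}$ by restricting these coefficients to $S$. It is the part of weighted degree zero for the weights $\mathrm{wt}(x_i)=\nu_i$ and $\mathrm{wt}(z_j)=0$. To determine it, we evaluate the eikonal equation at the points of $U$.

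\begin{proposition}\label{peak}
If $e\in f_1\cdots f_n\cA$ peaks at $w\in U$, then
\[
w\big(\Gamma(e,e)/e^2+(\deg e)^2\big)>0.
\]
\end{proposition}

\begin{proof}
We first show that, for $h\in\cA\setminus\{0\}$ and $k'>0$,
\begin{equation}\label{lower}
h\vartheta\in\Omega_{k'}\quad\Longrightarrow\quad w(h)\geq-k'.
\end{equation}
Fix $k>0$, and take $\phi$ and the $h_j$ from Proposition \ref{model}(3). Consider the regions $R_\tau\subset Y$ of points $(e^{-\tau\nu_1}x_1',\dots,e^{-\tau\nu_r}x_r',z)$, where $(x',z)$ runs through a small closed ball in $(\C^*)^r\times S$. Given finitely many $G\in\cK^*$, formula \eqref{mono} lets us choose the ball so that $|G|$ is comparable to $e^{-\tau w(G)}$ on $R_\tau$ as $\tau\to\infty$. We do this for $h$, $\phi$, the $h_j$, and a local equation of a hypersurface outside which $Y$ is identified with an open subset of $V$.

For large $\tau$, Proposition \ref{model}(4) then lifts $R_\tau$ to $X$. Since $w(h_j)\geq-k-c$, on the lift we have $u\leq(1+c'/k)\tau+O(1)$, with $c'$ independent of $k$. The integral of $|\vartheta|^2$ over $R_\tau$ is bounded below. So finiteness of the norm of $h\vartheta$ forces $-w(h)\leq k'(1+c'/k)$. Letting $k\to\infty$ proves \eqref{lower}.

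Now let $\lambda=\deg e$, which we may assume positive, and suppose that $E=\Gamma(e,e)+\lambda^2e^2$ is nonzero. The form $e\vartheta$ lies in $\cE_\lambda$. Proposition \ref{eikonal} and \eqref{lower} give $2n\,w(E)+w(e)>-\lambda-4n\lambda$. Since $w(e)=-\lambda$, we get $w(E)>2w(e)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nf}]
For monomials $\mathfrak a=ax^m$ and $\mathfrak a'=a'x^{m'}$ with $a,a'\in\C(S)^*$, put
\[
Q(\mathfrak a,\mathfrak a')=\Gamma_0(d\mathfrak a,d\mathfrak a')/(\mathfrak a\mathfrak a')\in\C(S).
\]
This pairing is symmetric and turns products into sums. For $w\in U$, order the exponents by their weight and break ties lexicographically. Each $e\in\cK^*$ then has a leading monomial $\mathfrak a$, and $\Gamma(e,e)/e^2$ equals $Q(\mathfrak a,\mathfrak a)$ up to higher terms. In the situation of Proposition \ref{peak}, we therefore have
\begin{equation}\label{quad}
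Q(\mathfrak a,\mathfrak a)=-(\deg e)^2.
\end{equation}

Fix a nonconstant $e\in f_1\cdots f_n\cA$ that peaks in $U$ and satisfies $ex_i^{\pm1},ez_j\in\cA$, and put $\lambda=\deg e$. As $w$ varies, $e$ has only finitely many leading monomials, because the support of a power series has finitely many minimal elements.

Let $h=x^mp(z)$, with $m\in\mathbb Z^r$ and $p$ a nonzero polynomial. For large $N$, the function $e^Nh$ lies in $f_1\cdots f_n\cA$ and peaks at some $w_N\in U$. For infinitely many $N$, the leading monomial of $e$ at $w_N$ is the same $\mathfrak a$, and \eqref{quad} reads
\begin{equation}\label{quadN}
N^2Q(\mathfrak a,\mathfrak a)+2NQ(\mathfrak a,h)+Q(h,h)=-\big(\deg(e^Nh)\big)^2.
\end{equation}
Three values of $N$ show that $Q(h,h)$ is a real constant. By polarization, so is $Q(h,h')$ for any two functions of this form. Taking $h'=z_j$ and $h'=z_j-1$ gives $\Gamma_0(dh,dz_j)=0$. This proves \eqref{nfeq} with $b_{ij}=Q(x_i,x_j)$.

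It remains to examine the range of $b$. Let $e$ peak at $w$, with weights $\nu$, and take $h=x^m$. Then $\deg(e^Nh)\geq N\lambda-\langle m,\nu\rangle$ and $\deg(e^Nh)=N\lambda+O(1)$. Comparing the coefficients of $N^2$ and $N$ in \eqref{quadN} yields
\[
\lambda\langle m,\nu\rangle\geq\min_{m'}\langle m',bm\rangle,
\]
where $m'$ runs through the finitely many leading exponents of $e$. By homogeneity and continuity, this holds for all $m\in\R^r$. Applying it to $\pm m\in\ker b$ shows that $\nu\perp\ker b$, so $\nu$ lies in the range of $b$.
\end{proof}

\section{First integrals of the geodesic flow}\label{integrals}

By Proposition \ref{cometric}, $H$ and $D$ extend holomorphically to the holomorphic cotangent bundle $T^*X$, and the elements of $\cL$ are meromorphic there. The normal form describes complex geodesics near infinity, so we need a growth estimate that holds for them too.

Let $f\in\cA_k$, and shrink $V$ so that $f$ and $g^{-1}$ are regular on it. Then $D$ is a regular vector field on the affine variety $T^*V$, and $D^lf$ is the restriction of a polynomial of degree $O(l)$. On $T^*M$, Bernstein's inequality gives $|D^lf|\leq(k|v|)^l\max_M|f|$.

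We now use Sadullaev's theorem \cite{Sa}. If $A$ is a nonpluripolar compact subset of an irreducible affine variety and $A'$ is any compact subset, then $\max_{A'}|p|\leq C^{\deg p}\max_A|p|$ for all polynomials $p$. We take for $A$ the image of a small ball in $T^*M$, which is maximally totally real. This gives
\begin{equation}\label{type}
|D^lf|\leq C^{l+1}\qquad\forall\,l\geq0
\end{equation}
on each compact subset of $T^*V$. By the maximum principle across $\{q=0\}$, the same holds on each compact subset of $T^*X$.

\begin{proposition}\label{ode}
Every $f\in\cA$ is annihilated by a nonzero polynomial in $D$ with coefficients in the field $\cL^D=\{F\in\cL:DF=0\}$.
\end{proposition}

\begin{proof}
Take coordinates from Proposition \ref{nf}, and write covectors as $\sum c_i\,dx_i/x_i+\sum p_j\,dz_j$. Then $H=\frac12\langle c,bc\rangle+O(x)$, and Hamilton's equations are
\begin{equation}\label{ham}
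\dot x_i=x_i\big((bc)_i+O(x)\big),\qquad(\dot c,\dot z,\dot p)=O(x),
\end{equation}
where $O(x)$ denotes holomorphic functions vanishing on $\{x=0\}$. Choose $c^0$ such that all entries of $bc^0$ are negative. A trajectory starting close to $(x,z,c,p)=(0,z(o),c^0,0)$ stays close to this point for all times $s\geq0$, and $x$ decays exponentially. Hence $c$ converges exponentially to a limit $c^\infty$, and so do $z$ and $p$.

Consider such a trajectory whose initial point has $x_1\cdots x_r\neq0$ and lies over the open set where $Y$ is identified with part of $V$. Write $x_i=e^{\mu_is}x_i'$, where $\mu=bc^\infty$ and $\operatorname{Re}\mu_i\leq-\delta<0$. We claim that for every $N$, the functions $x',c,z,p$ are exponential polynomials, that is, finite sums of terms $as^je^{\beta s}$, up to $O(e^{-Ns})$. This is clear for small $N>0$. If it holds for $N$, then the terms $O(x)$ in \eqref{ham} are exponential polynomials up to $O(e^{-(N+\delta)s})$. Integrating from $s=\infty$ gives the claim with $N+\delta$ for $c,z,p$. It then follows for $x'$ from $\frac d{ds}\log x_i'=(b(c-c^\infty))_i+O(x)$.

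Since $f$ is a Laurent monomial times a unit, its restriction $f(s)$ to the trajectory has the same property. So the Laplace transform $\int_0^\infty f(s)e^{-\beta s}ds$ extends meromorphically to all $\beta\in\C$. By \eqref{type}, for large $\operatorname{Re}\beta$ it equals $\sum_lf^{(l)}(0)\beta^{-l-1}$, which converges near $\infty$. It is therefore rational, and $f(s)$ is an exponential polynomial.

Thus at each point of an open set of initial conditions, one of the determinants $\det(D^{i+j}f)_{0\leq i,j\leq d}$ vanishes. By Baire's theorem, one of them vanishes identically. It is the Wronskian of $f,Df,\dots,D^df$, so these elements are linearly dependent over $\cL^D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F=(F_1,\dots,F_N)$ be the embedding from Proposition \ref{model}(1), and let $G\neq0$ be a monomial in the $F_i$ and $DF_i$. By Proposition \ref{ode} and the Leibniz rule, $G$ is annihilated by a monic operator
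\[
\chi_G(D)=D^d+I_1D^{d-1}+\dots+I_d,\qquad I_j\in\cL^D,
\]
which we take of minimal order. The Leibniz rule also shows that $G$ satisfies \eqref{type}.

By minimality, $\det(D^{i+j}G)_{0\leq i,j<d}$ is nonzero. So at a general point of $T^*X$, the polynomial $\chi_G$ gives the shortest linear recurrence for the sequence $D^lG$, and its roots are bounded by the constant in \eqref{type}. Hence the meromorphic functions $I_j$ are locally bounded, and therefore holomorphic on $T^*X$. By uniqueness of $\chi_G$, they are real on $T^*M$ and homogeneous of degree $j$, so they are Killing tensors. Along any geodesic, $G$ is a bounded solution of a linear equation of order $d$ with constant coefficients. It is thus a trigonometric polynomial with at most $d$ terms, which proves (1).

Let $T_v$ be the closure of the orbit of $v\in T^*M$. Finitely many of the $D^lF_i$ embed $T^*M$ in a Euclidean space, and by (1) we can choose them to obey a linear system with constant coefficients on $T_v$. Hence $T_v$ is an embedded torus with a dense linear flow. It is isotropic by Herman's argument: the restricted symplectic form is invariant under all translations and exact, so it vanishes.

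Write $\chi_G(D)=D^j\widetilde\chi_G(D)$, where the constant term $K_G$ of $\widetilde\chi_G$ is not identically zero. Along each geodesic, $\widetilde\chi_G(D)G$ is a bounded polynomial in $s$, so it is constant. It is therefore a Killing tensor, and averaging over $T_v$ with its Haar probability measure gives
\[
\big(\widetilde\chi_G(D)G\big)(v)=K_G(v)\int_{T_v}G.
\]
Call $v$ generic if none of the countably many $K_G$ vanishes at $v$. Almost every $v$ is generic. If $v$ is generic and all Killing tensors take the same values at $v$ and $v'$, then the Haar measures of $T_v$ and $T_{v'}$ have the same moments in $(F,DF)$. They therefore coincide, and $v'\in T_v$.

Now choose a maximal family $K=(K_1,\dots,K_{2n-\ell})$ of Killing tensors with $K_1=H$ whose differentials are independent at some point. By analyticity, they are independent almost everywhere. The map $K$ is proper, so by Sard's theorem its regular fibers fill an open set of full measure. By maximality, every Killing tensor is constant on the components of these fibers. The component through a generic $v$ is thus $T_v$, which gives $1\leq\ell\leq n$. Generic points are dense, so Ehresmann's theorem and continuity show that all components of regular fibers are isotropic tori. This proves (2).
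\end{proof}

\end{document}
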